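\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
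\newcommand{\s}{\sigma}
\newcommand{\fy}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\ngl}{\mathrm{negl}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}

\begin{document}

\title[Concentration above the threshold]{Infinite-time concentration\\ above the threshold of mass-shift\\ for the planar critical Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing Klein-Gordon equation in the plane with a nonlinearity of Trudinger-Moser growth, it is known that in the case of mass-shift every solution with energy up to a threshold $m$ either scatters or blows up in finite time. We prove that this dichotomy fails at every energy above $m$. We construct solutions which are global and bounded in the energy space for positive times, and which concentrate exactly the energy $m$ at one point as $t\to\I$, faster than exponentially. The concentrating part is a Moser bubble with a Liouville core. It is kept from collapsing in finite time by a resonant self-interaction of the radiation.
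\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is the long-time behavior of the nonlinear Klein-Gordon equation (NLKG) in two space dimensions
\EQ{\label{NLKG}
 \ddot u-\De u+u=f'(u),\qquad u(t,x):\R^{1+2}\to\R,}
where $f$ is focusing and has the energy-critical exponential growth. The model is
\EQ{\label{model}
 f(u)=\la\frac{e^{u^2}-1-u^2-u^4/2}{1+|u|^\be},\qquad \la>0,\ \be\ge2,}
a constant in the exponent being removable by rescaling $u$. The precise assumptions are in \S\ref{s:f}. The conserved energy is
\[
 E(u):=\int_{\R^2}\frac{|\dot u|^2+|\na u|^2+|u|^2}{2}-f(u)\,dx.
\]

Ibrahim, Masmoudi and Nakanishi \cite{IMN1} extended to \eqref{NLKG} the scattering/blowup dichotomy of Kenig and Merle \cite{KM}. They found that the threshold depends on the Trudinger-Moser constant (see also \cite{IMN3})
\EQ{\label{def c}
 c:=\sup\Big\{2\|\fy\|_2^{-2}\int f(\fy)\,dx\ \Big|\ 0\ne\fy\in H^1,\ \|\na\fy\|_2^2\le4\pi\Big\}.}
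If $c<1$, which is the case of \emph{mass-shift}, then NLKG has no ground state. The threshold is then
\[ m:=2\pi, \]
the energy of the ground state of a different equation, with the mass $c$ in place of $1$. In \cite{IMN2} the same authors proved that the dichotomy holds at the threshold as well. Thus every solution with $E(u)\le m$ either scatters in both time directions or blows up in both. This is unlike the critical wave equation, where the threshold level contains the ground state and two orbits converging to it \cite{DM}.

Since nothing at the level $m$ obstructs the dichotomy, one may suspect that it continues to higher energies, so that $m$ is only a limitation of the variational method. The classifications above the ground state in \cite{NS,KNS}, and that of Roy \cite{Roy} for the critical NLKG in dimensions $3$, $4$ and $5$, do not cover \eqref{NLKG}. The non-scattering global solutions of the critical wave equation in \cite{DK,JM} are built on rescaled static solutions, while \eqref{NLKG} has no scaling and no limit equation with a ground state of finite energy. Concentration for the exponential nonlinearity has been analyzed for elliptic and parabolic problems \cite{AS,Druet,LRS}, but we know of no published construction of a global solution of \eqref{NLKG} which concentrates.

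We will prove that the dichotomy fails at \emph{every} energy above $m$, by concentration in infinite time. Together with \cite{IMN1,IMN2}, this determines exactly the energies at which it holds.

The mechanism is as follows. A concentrated Moser function of height $\ga$ looks like $p\log(1/|x|)$ away from its core, with $p=2/\ga$. Its energy is $m+P(p)$ for some increasing function $P$ with $P(0)=0$, so that it is driven towards $p=0$, which is blow-up. If it sits on a background solution $U$ with $U(t,0)=\rho$, then its energy relative to $U$ becomes
\[ m+P(p)-2\pi p\rho. \]
For $\rho>0$ this has a minimum below $m$ at some $p>0$. Hence a positive background restores a ground state, much as a forcing term restores compactness in critical elliptic problems \cite{Tar}. A free wave cannot provide such a background, because all its time frequencies satisfy $|\tau|\ge1$. We use instead two rotating waves which vanish at the origin, with the frequencies $\Om$ and $4\Om$. Their quintic interaction has the frequency $0$, and it produces $\rho(t)\sim t^{-\nu}>0$ with finite energy.

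The main difficulty is that the core of the bubble has the size $\mu\approx e^{-\ga^2/2}$. The linearized potential therefore varies at the rate $\ga^2/t$, where $\ga$ is a power of $t$, while the energy well has only the depth $\ga^{-2}$, up to a logarithm. The usual energy estimate would lose a factor like $e^{C\ga^2}$. We overcome this by a virial identity based on the nonlinear dilation $\fy(r)\mapsto s^{-1/2}\fy(r^s)$, which preserves the Dirichlet norm of radial functions on the disk (cf.~\cite{Moser,AOT}). It yields a monotonicity formula with the optimal constant. It also controls the kinetic energy in the core with a gain of $\ga^2$, and this gain pays for the fact that the dilation is not a symmetry of $f$.

The frame of the construction is standard. We solve backward in time and use compactness as in Merle \cite{Merle}, and we control the unstable mode by a topological argument as in C\^ote, Martel and Merle \cite{CMM}. Correcting an energy by a virial term is an idea of Rapha\"el and Szeftel \cite{RS}. Jendrej \cite{J} used it to attach a bubble to a given background solution of the critical wave equation, and his work is the closest to ours in method.

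\subsection{The exponential nonlinearity}\label{s:f}
We assume that $f\in C^5(\R)$ is even and that, for some $\la_0,\la>0$ and $\be\ge2$,
\begin{align}
 &|\p_u^n(f(u)-\la_0u^6/6)|\lec|u|^{8-n} &&(|u|\le1,\ n\le5),\label{f0}\\
 &|\p_u^n(u^\be e^{-u^2}f(u)-\la)|\lec u^{-2-n} &&(u\ge1,\ n\le3).\label{f1}
\end{align}
Let $G=K_0$ be the modified Bessel function, so that $(1-\De)G=2\pi\delta_0$, and define $\ell>0$ by $G(r)=\log(\ell/r)+O(r^2|\log r|)$ as $r\to0$. We assume in addition that
\EQ{\label{f2}
 \be>2,\qquad\text{or}\qquad \be=2\ \text{ and }\ \la<2(e\ell)^{-2}.}
This is automatic in the case of mass-shift, see Remark \ref{r:c}. The model \eqref{model} satisfies \eqref{f0} and \eqref{f1}. An explicit example which satisfies our assumptions and all those of \cite{IMN2} is $f(u)=\la\sum_{n\ge4}u^{2n-2}/n!$ with small $\la$.

\subsection{The bubble and its energy}
For a large height $\ga$ and a small $\rho$, we define
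\EQ{\label{param}
 &\s:=\frac12\log\frac{2\ga^{\be-2}}{\la\ell^2},\qquad L:=\frac{\ga^2}2-\s,\qquad \mu:=\ell e^{-L},\\
 &p:=\frac2\ga,\qquad q:=\frac{\ga-\rho}{L},\qquad W_{\ga,\rho}(x):=q\,G\big(\sqrt{|x|^2+\mu^2}\big).}
Regarding $\s$ as a function of $p$, we put
\EQ{\label{def P}
 P(p):=\pi(\s-1)p^2,\qquad\text{so that}\quad P'(p)=2\pi p\Big(\s-\frac{\be+2}4\Big).}
If $\be=2$, then $P''$ is a constant, which is positive by \eqref{f2}. If $\be>2$, then $P''(p)\sim\log(1/p)$ for small $p$. In both cases $pP'''(p)=-\pi(\be-2)$. Hence for small $\rho>0$ there is a unique small $p_*=p_*(\rho)>0$ such that
\EQ{\label{def p*}
 P'(p_*)=2\pi\rho.}

\subsection{Main result}
A solution is a function $u$ with $(u,\dot u)$ continuous in the energy space $H^1\times L^2$. It scatters for $t\to\I$ if it approaches a solution of the free Klein-Gordon equation in that space.

\begin{theorem}\label{main}
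Assume \eqref{f0}--\eqref{f2}. For every $E>m$ and every $\nu\in(5/2,11/4]$, there is a solution $u$ of \eqref{NLKG} on $[0,\I)$ with $E(u)=E$, which is bounded in the energy space and does not scatter. More precisely, there are a free solution $\phi$ with the free energy $E-m$ and a function $\ga(t)$ such that, with $\mu(t)$ given by \eqref{param},
\[
 \Big\|u(t)-\phi(t)-\frac2{\ga(t)}G\big(\sqrt{|x|^2+\mu(t)^2}\big)\Big\|_{H^1}+\|\dot u(t)-\dot\phi(t)\|_2\to0
\]
as $t\to\I$. The quotient $\ga(t)/t^\nu$ if $\be=2$, and $\ga(t)/(t^\nu\log t)$ if $\be>2$, tends to a positive constant.
\end{theorem}

In particular, $u-\phi\to0$ in $L^2$, while $|\na(u-\phi)|^2dx$ converges to $4\pi\delta_0$, and the core shrinks like $e^{-Ct^{2\nu}}$ or faster. The proof also shows that $\ga(u(t,\mu y)-\ga)$ converges in $H^1_{loc}$ to the Liouville profile $-\log(1+|y|^2)$. The solution is even in $x$ but not radial. We make no claim about its behavior for negative times, or about radial solutions.

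The theorem follows from two independent statements. We call $U$ a \emph{positive background} of order $\nu\ge1$ if it is an even solution of \eqref{NLKG} for large $t$, if $(U,\dot U)$ is bounded and continuous in $H^2\times H^1$, and if
\EQ{\label{U}
 &\|U(t)\|_{W^{1,\I}}+\|\dot U(t)\|_{W^{1,\I}}\lec t^{-1/2},\\
 &\rho(t):=U(t,0)\quad\text{satisfies}\quad\dot\rho=-\nu\rho_0t^{-\nu-1}\big(1+O(t^{-3\de})\big),}
for some $\rho_0>0$ and $0<\de\le1/3$. Then $\rho=\rho_0t^{-\nu}(1+O(t^{-3\de}))$.

\begin{proposition}\label{back}
For every $E_0>0$ and $\nu\in(5/2,11/4]$, there is a positive background $U$ of order $\nu$ with $E(U)=E_0$, which scatters for $t\to\I$.
\end{proposition}

\begin{theorem}\label{bubble}
For every positive background $U$, there are $t_0$, a solution $u$ on $[t_0,\I)$ with $E(u)=m+E(U)$, and a function $\ga(t)$ such that
\[
 \|u-U-W_{\ga,\rho}\|_{H^1}+\|\dot u-\dot U\|_2+|2/\ga-p_*(\rho)|\le t^{-\nu-\de}\qquad(t\ge t_0).
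\]
\end{theorem}

Proposition \ref{back} is proved in \S\ref{s:back}, and Theorem \ref{bubble} in \S\ref{s:exp}--\S\ref{s:con}.

\subsection{Notation and some preliminary estimates}
We write $g:=f'$, $\|\cdot\|_n$ for the $L^n(\R^2)$ norm, $\LR{\cdot|\cdot}$ for the $L^2$ pairing, $\LR y:=\sqrt{1+|y|^2}$, and $(r,\theta)$ for the polar coordinates of $x$. All the functions of space are even. We denote by $\bar v$ the angular mean of $v$, and put $v^\perp:=v-\bar v$. By evenness,
\EQ{\label{hardy}
 4\int_0^{2\pi}|v^\perp|^2d\theta\le\int_0^{2\pi}|\p_\theta v|^2d\theta.}

By the Trudinger-Moser inequality, $e^{Cw^2}-1$ is bounded in $L^n$ if $\|w\|_{H^1}$ is small enough, depending on $C$ and $n$. Hence there is $\e_0>0$ such that $g:H^1\to L^2$ is Lipschitz, and $g'(u)$ is bounded in $L^4$, on the $\e_0$-neighborhood in $H^1$ of any bounded subset of $H^2$. By the energy inequality, NLKG is then locally wellposed in the energy space. The existence time is uniform for the data within the distance $\e_0/2$ of a bounded subset of $H^2\times H^1$, and the $H^2\times H^1$ regularity persists.

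The linearized Liouville operator is
\[
 \cL:=-\De-V,\qquad V(y):=8\LR y^{-4}\le2|y|^{-2}.
\]
With $\zeta(y):=\log(1+|y|^2)$, we have
\EQ{\label{means}
 \int V\,dy=\int V\zeta\,dy=8\pi,\qquad\int V\log|y|\,dy=0.}
We consider $\cL$ as a quadratic form on the space with the norm $\|\na v\|_2+\|V^{1/2}v\|_2$, in which $C_0^\I$ is dense. By the stereographic projection it is the form of $-\De_{S^2}-2$ on $H^1(S^2)$. So it has exactly one negative direction, and its even kernel is spanned by
\[ Z_0(y):=\frac{1-|y|^2}{1+|y|^2}. \]
Consequently $\cL$ has exactly one negative eigenvalue $-k^2$ in $L^2$. Its normalized eigenfunction $\cY$ is radial, exponentially decaying and orthogonal to $Z_0$, and
\EQ{\label{spec}
 \LR{\cL v|v}\ge-k^2\LR{v|\cY}^2.}
We fix a radial $Z\in C_0^\I$ with $\int Z\,dy=1$, $\LR{Z|Z_0}\ne0$ and $\LR{Z|\cY}=0$.

\begin{lemma}\label{prelim}
There is $c_1>0$ such that every even $v\ne0$ in the above space with $\LR{v|Z}=0$ satisfies
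\begin{align}
 &\LR{\cL v|v}+2k^2\LR{v|\cY}^2\ge c_1\|\na v\|_2^2,\label{coer}\\
 &\int\LR y^{-9/4}\exp\big(c_1v^2/\|\na v\|_2^2\big)\,dy\lec1.\label{wTM}
\end{align}
\end{lemma}
\begin{proof}
The form in \eqref{coer} is non-negative by \eqref{spec}. It is a compact perturbation of the squared norm, and among even functions it vanishes only on $\R Z_0$. This gives \eqref{coer}.

For \eqref{wTM}, let $\|\na v\|_2=1$. Decompose $\R^2$ into a disk containing the support of $Z$ and dyadic annuli, numbered by $n\ge0$. By the Poincar\'e inequality and $\int Z=1$, the mean $v_n$ of $v$ over the $n$-th piece satisfies $v_n^2\lec1+n$. By the Trudinger-Moser inequality and scaling, the integral of $\exp(2c_1(v-v_n)^2)$ over that piece is $O(4^n)$. The sum over $n$ converges if $c_1$ is small.
\end{proof}

\section{Construction of a positive background}\label{s:back}
In this section we prove Proposition \ref{back}. Let $\al:=\nu/5\in(1/2,11/20]$ and $a(t):=a_0\LR t^{-\al}$ with $a_0>0$. Note that $a\in L^2(\R)$.

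\subsection{Two rotating waves}
Let $J_n$ be the Bessel function and $\xi(\tau):=\sqrt{\tau^2-1}$. Since $|J_2(s)|\le s^2/8$, dominated convergence gives, as $\Om\to1+0$,
\begin{multline*}
 \xi(\Om)^{-8}\int_0^\I G(r)J_2(\xi(\Om)r)^4J_8(\xi(4\Om)r)\,r\,dr\\
 \to8^{-4}\int_0^\I G(r)J_8(\sqrt{15}\,r)\,r^9dr.
\end{multline*}
The limit is positive by the formula $\int_0^\I r^{n+1}K_0(r)J_n(\xi r)\,dr=2^nn!\,\xi^n(1+\xi^2)^{-n-1}$. We fix $\Om>1$ such that the integral on the left is positive, and call it $I_0$. We also fix a real $\chi\in C_0^\I(\R)$ with $\chi(0)=1$, supported in $|\tau|<\min(\Om-1,1/10)$.

For $(\Om_1,n_1):=(\Om,2)$ and $(\Om_2,n_2):=(4\Om,8)$, define
\begin{align*}
 \psi_j(t,x)&:=\frac{e^{in_j\theta}}{2\pi}\int e^{it\tau}\chi(\tau-\Om_j)J_{n_j}(\xi(\tau)r)\,d\tau,\\
 \phi_j(t,x)&:=\int a(s)e^{i\Om_js}\psi_j(t-s,x)\,ds\\
 &\phantom{:}=\frac{e^{in_j\theta}}{2\pi}\int e^{it\tau}(\hat a\chi)(\tau-\Om_j)J_{n_j}(\xi(\tau)r)\,d\tau,
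\end{align*}
and $\phi:=\operatorname{Re}(\phi_1+\phi_2)$. These are even free solutions vanishing at $x=0$. The spatial Fourier transform of $\psi_j$ is in $C_0^\I(\R^2\setminus\{0\})$. By Plancherel, $\phi$ is bounded in every $H^n$. Its free energy is a positive multiple of $a_0^2$, so we can choose $a_0$ to make it equal to $E_0$.

We claim that for every space-time derivative $\p$ of any order,
\EQ{\label{decay}
 \|\p\phi_j(t)\|_n\lec\LR t^{-\al}\qquad(7\le n\le\I).}
Let $|t|$ be large, and decompose $a=\sum_Sa_S$ smoothly over dyadic $S\ge1$, with $a_S$ supported in $|s|\le2S$. Then
\[ \|a_S\|_{L^1}\lec S^{1-\al},\qquad\|a_S\|_{L^2}\lec S^{1/2-\al},\qquad\|\hat a_S\|_{L^1}\lec S^{-\al}. \]
By the decay of the Bessel functions, the corresponding piece of $\p\phi_j$ is $O(S^{-\al}\LR x^{-1/2})$. This proves \eqref{decay} for the sum over $S\ge|t|/4$.

A piece with $S<|t|/4$ is $O(S^{1-\al}|t|^{-1})$ by the dispersive estimate for $\psi_j$. Moreover, it decays rapidly in $t$ on $|x|\ll|t|$ by non-stationary phase, so it is also $O(S^{-\al}|t|^{-1/2})$. The sum of these pieces is therefore $O(|t|^{-(1+\al)/2})$ in $L^\I$, and it is bounded in $L^2$. Since $\frac57\cdot\frac{1+\al}2\ge\al$, interpolation gives \eqref{decay}.

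\subsection{The nonlinear solution}
Let
\[ \cA F(t):=\int_t^\I\frac{\sin((s-t)\LR\na)}{\LR\na}F(s)\,ds. \]
By \eqref{f0} and \eqref{decay}, we have $\|g(\phi)\|_{H^3}\lec t^{-5\al}$. On the ball $\|z\|_{H^4}\le t^{-\al}$, the map $z\mapsto g(\phi+z)$ is Lipschitz from $H^4$ to $H^3$ with a constant $O(t^{-4\al})$. Since $4\al>2$, the contraction principle gives for large $t$ a solution of $z=\cA g(\phi+z)$ with
\[ \|(z,\dot z)\|_{H^4\times H^3}\lec t^{1-5\al}. \]
Then $U:=\phi+z$ is an even scattering solution with $E(U)=E_0$, and it satisfies the first line of \eqref{U}.

\subsection{The value at the origin}
Put $F_2:=g(U)-\la_0\phi^5$. By \eqref{f0} and \eqref{decay} with $n=7,8$,
\[ \|F_2\|_{W^{3,1}}\lec t^{-4\al}\|z\|_{H^3}+t^{-7\al}\lec t^{-7\al}. \]
The dispersive estimate $\|e^{is\LR\na}F\|_\I\lec\LR s^{-1}\|F\|_{W^{3,1}}$ then yields
\EQ{\label{F2}
 |\p_t\cA F_2(t,0)|\lec t^{-7\al}\log t=t^{-\nu-1-(2\al-1)}\log t.}

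Since $\phi(t,0)=0$, it remains to compute $\cA(\phi^5)(t,0)$, which depends only on the angular mean of $\phi^5$. Among the products of five factors from $\phi_1,\phi_2$ and their complex conjugates, only $\phi_1^4\overline{\phi_2}$ and its conjugate have the angular momentum $0$. So that mean is
\[ F_1:=\tfrac5{16}\operatorname{Re}(\phi_1^4\overline{\phi_2}), \]
and its time frequencies lie in $[-1/2,1/2]$, where $\p_t^2-\De+1$ is elliptic. Take an even $\tilde\chi\in C_0^\I(-3/5,3/5)$ equal to $1$ on $[-1/2,1/2]$, and put
\[ \Gamma(s,x):=\frac1{(2\pi)^2}\int e^{is\tau}\tilde\chi(\tau)\,G\big(\sqrt{1-\tau^2}\,|x|\big)\,d\tau. \]
Then $|\Gamma|\lec_n\LR s^{-n}G(|x|/2)$ and $\int\Gamma\,ds=G/(2\pi)$. The space-time convolution $\Gamma*F_1$ solves the Klein-Gordon equation with the source $F_1$, and it tends to $0$ in the energy space as $t\to\I$. Hence $\cA F_1=\Gamma*F_1$.

Now $|\psi_j(s,x)|\lec_n\LR x^n\LR s^{-n}$ and $\int e^{-i\Om_js}\psi_j\,ds=e^{in_j\theta}J_{n_j}(\xi(\Om_j)r)$. Hence for $l=0,1$,
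\[
 \p_t^l\big(e^{-i\Om_jt}\phi_j\big)=a^{(l)}(t)\,e^{in_j\theta}J_{n_j}(\xi(\Om_j)r)+O\big(\LR x^5\LR t^{-\al-l-1}\big).
\]
Inserting this into $\Gamma*\p_tF_1$, we obtain
\[ \p_t\cA F_1(t,0)=\tfrac5{16}I_0\,\p_t(a^5)+O(t^{-\nu-2}). \]
Together with \eqref{F2}, this proves the second line of \eqref{U}, with $\rho_0=\frac5{16}\la_0I_0a_0^5>0$ and any positive $\de<(2\al-1)/3$.\qed

\section{Expansion around the bubble}\label{s:exp}
From now on $U$ is a fixed positive background, $p_*=p_*(\rho(t))$, and $t$ is large. In this section and the next, we consider an even solution $u=U+\eta$ of class $H^2\times H^1$, decomposed as
\[ \eta=W+w,\qquad W:=W_{\ga(t),\rho(t)}. \]
We use the rescaled functions and the norm
\[ v(y):=w(\mu y),\qquad v_1(y):=\mu\dot\eta(\mu y),\qquad X:=\|w\|_{H^1}+\|\dot\eta\|_2, \]
and we assume throughout that
\EQ{\label{boot}
 \LR{v|Z}=0,\qquad X+|p-p_*|\le t^{-\nu-\de}.}
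Then
\[ t^\nu\lec\ga\lec t^\nu\log t,\qquad\ga\rho+|\s|\lec\log\ga,\qquad\ga X+|p/p_*-1|\to0. \]
We write $\ngl$ for any quantity which is $O(\mu^{c'})$ for some $c'>0$. It is smaller than every power of $t$. The size of the admissible errors is
\EQ{\label{eps}
 \e(t):=t^{-2\nu-5\de/2}\ \gec\ \ga X^3+\ga^{-3}\log^2\ga+t^{-1}\ga^{-2}.}
All the constants, and all the $o(1)$ as $t\to\I$, depend only on $f$ and $U$. We define the core and a weight by
\[ \cC:=\{|x|\le\mu^{7/8}\},\qquad\om(y):=\LR y^{-7/2},\qquad\|v\|_\om^2:=\int\om v^2dy. \]

\subsection{The profile and the nonlinearity}
\begin{lemma}\label{prof}
We have $q=p+O(\ga^{-3}\log\ga)$, $|\p_\ga W|+|\p_\rho W|\lec1$, and
\begin{align}
 &\|(1-\De)W-\tfrac q4\mu^{-2}V(\cdot/\mu)\|_2\lec\mu,\label{eqW}\\
 &\tfrac12\|W\|_{H^1}^2=m-2\pi p\rho+\pi(\s-\tfrac12)p^2+O(\ga^{-7/2}),\label{normW}\\
 &(\p_\ga W)(\mu y)=Z_0(y)+O(\ga^{-3/2}(1+\zeta)).\label{dW}
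\end{align}
\end{lemma}
\begin{proof}
Put $s:=\sqrt{r^2+\mu^2}$ and $j(r):=-rG'(r)$. Then $j'=-rG$, $0<j<1$, and $j=1+O(r^2G)$ near $0$. By direct computation,
\[ (1-\De)G(s)=\frac{2\mu^2j(s)}{s^4}+\frac{\mu^2G(s)}{s^2}=\frac{2\mu^2}{s^4}+O\Big(\frac{\mu^2}{s^2}\Big), \]
which gives \eqref{eqW}. We have $\log(\ell/s)=L-\zeta/2$ with $y=x/\mu$. So \eqref{means} gives
\[ \|W\|_{H^1}^2=\frac{q^2}4\int V\Big(L-\frac\zeta2\Big)dy+\ngl=2\pi q^2\Big(L-\frac12\Big)+\ngl. \]
Then \eqref{normW} follows from $q^2L=(\ga-\rho)^2/L=2-2p\rho+\s p^2+O(\ga^{-4}\log^2\ga)$. Finally, $\p_\rho W=-G(s)/L$ and
\[ \p_\ga W=(1-q\,\p_\ga L)\frac{G(s)}L+q\,\p_\ga L\,\frac{j(s)}{1+|y|^2},\qquad q\,\p_\ga L=2+O(\ga^{-3/2}), \]
which give the remaining assertions.
\end{proof}

The equation for $\eta$ is $\ddot\eta-\De\eta+\eta=\Phi_\eta$, where
\[ \Phi(U,\eta):=f(U+\eta)-f(U)-g(U)\eta, \]
and the subscripts denote the partial derivatives. We put $B:=U+W$, so that $u=B+w$, and $\cE:=\exp(3\ga|v|+v^2)$. By \eqref{wTM}, for each fixed $n$ and large $t$,
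\EQ{\label{moments}
 \int\LR y^{-9/4}\cE^n\,dy\lec1,\qquad\int\LR y^{-9/4}|v|^n\,dy\lec X^n.}

\begin{lemma}\label{nonlin}
For $x=\mu y\in\cC$ and $0\le\vartheta\le1$, we have
\begin{align}
 &\mu^2f^{(n)}(B)=(2\ga)^{n-2}\big[V+O(\ga^{-3/2}\LR y^{-3.7})\big]&&(n\le2),\label{core1}\\
 &\mu^2|f^{(n)}(B+\vartheta w)|\lec\ga^{n-2}\LR y^{-3.7}\cE&&(n\le3).\label{core2}
\end{align}
Outside the core,
\EQ{\label{outer}
 &\int_{\R^2\setminus\cC}(1+G)(|\Phi|+|\eta\Phi_\eta|)+t^{-1/2}|\Phi_U|\,dx\lec\e/t,\\
 &\int_{\R^2\setminus\cC}|\Phi_\eta|(1+|w|)\,dx\lec1.}
\end{lemma}
\begin{proof}
In $\cC$ we have $B=\ga-q\zeta/2+\ngl$ and $\zeta\le(1/8+o(1))\ga^2$. Hence
\EQ{\label{B2}
 B^2=\ga^2-2\zeta+\tfrac14q^2\zeta^2+O(\ga^{-2}\zeta\log\ga)+\ngl,}
with $\frac14q^2\zeta\le\frac18+o(1)$. In particular $e^{B^2-\ga^2}\lec\LR y^{-15/4+o(1)}$. By \eqref{param}, $\la\ga^{-\be}e^{\ga^2}=2\ga^{-2}\mu^{-2}$. So \eqref{core1} follows from \eqref{f1}, and \eqref{core2} follows from $|f^{(n)}(u)|\lec\LR u^{n-\be}e^{u^2}$.

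Outside $\cC$ we have $W^2\le q^2G(\mu^{7/8})G(r)\le(7/4+o(1))G(r)$. Hence $M:=|U|+|\eta|$ satisfies $e^{M^2}\lec(1+r^{-9/5})e^{Cw^2}$. By \eqref{f0} and \eqref{f1},
\[ |\Phi_\eta|\lec M^4|\eta|e^{M^2},\qquad|\Phi|\lec M^4\eta^2e^{M^2},\qquad|\Phi_U|\lec M^3\eta^2e^{M^2}. \]
We have $\|U\|_\I\lec t^{-1/2}$ and $\|\eta\|_n\lec\ga^{-1}\le t^{-1/2}$ for $2\le n<\I$. The function $r^{-9/5}G$ is in $L^{21/20}$. So the H\"older and Trudinger-Moser inequalities bound the first integral in \eqref{outer} by $Ct^{-2}\ga^{-2}\lec\e/t$, and the second one by a constant.
\end{proof}

Since $\cC$ has a negligible area, the functions $\Phi$, $\Phi_\eta$ and $\Phi_U$ can be replaced in the integrals over $\cC$ by $f(u)$, $g(u)$ and $g(u)$ respectively. Likewise, $V$ has a negligible integral over $|y|>\mu^{-1/8}$. We will use these facts without further mention.

\subsection{The relative energy}
Let
\[
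 \cH:=\frac12\|\dot\eta\|_2^2+\frac12\|\eta\|_{H^1}^2-\int\Phi\,dx,\qquad\cQ:=\|w\|_{H^1}^2-\int Vv^2dy.
\]
We subtract from $\cH$ its value at the bottom of the well:
\begin{align*}
 \cG&:=\cH-m-P(p_*)+2\pi p_*\rho,\\
 \cG_0&:=\tfrac12\|\dot\eta\|_2^2+\tfrac12\cQ+\Pi,\qquad\Pi:=P(p)-P(p_*)-P'(p_*)(p-p_*).
\end{align*}

\begin{lemma}\label{energy}
We have $\cG=\cG_0+O(\e)$ and
\EQ{\label{dG}
 \dot\cG=\frac{2\pi\nu\rho}t(p-p_*)+\frac1tO\big(\rho\|v\|_\om+\e\big).}
\end{lemma}
\begin{proof}
By Lemma \ref{nonlin}, \eqref{moments} and the Taylor expansion,
\[ \int\Phi\,dx=\frac\pi2p^2+\frac p4\int Vv\,dy+\frac12\int Vv^2dy+O(\e). \]
By \eqref{eqW}, $\LR{(1-\De)W|w}=\frac p4\int Vv\,dy+O(\e)$, so the linear terms in $\cH$ cancel. With \eqref{normW} we get
\[ \cH=m+P(p)-2\pi p\rho+\tfrac12\|\dot\eta\|_2^2+\tfrac12\cQ+O(\e), \]
which is the first assertion, by \eqref{def p*}.

Next, $\dot\cH=-\int\dot U\Phi_U\,dx$. In $\cC$ we have $\dot U=\dot\rho+\ngl$, and
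\[ \int_\cC g(u)\,dx=2\pi p+O(\ga^{-5/2}+\|v\|_\om) \]
by \eqref{core1}, \eqref{core2} and Cauchy-Schwarz. By \eqref{def p*}, the derivative of $2\pi p_*\rho-P(p_*)$ is $2\pi p_*\dot\rho$. Using \eqref{outer}, we obtain
\[ \dot\cG=-2\pi(p-p_*)\dot\rho+t^{-1}O(\rho\|v\|_\om+\e). \]
Now \eqref{dG} follows from \eqref{U} and $t^{-3\de}\rho|p-p_*|\lec\e$.
\end{proof}

\begin{remark}\label{r:c}
Let $\be=2$, and suppose that \eqref{f2} fails, that is, $\s\le1$. The above computations with $U=0$, $\rho=0$ and $w=0$ give, as $\ga\to\I$,
\[ \|W\|_2^2=(\pi+o(1))p^2,\qquad\int f(W)\,dx=(\tfrac\pi2+o(1))p^2, \]
and $\|\na W\|_2^2=4\pi+2\pi(\s-1)p^2+o(p^2)$. Multiplying $W$ by a factor $1-o(p^2)$ makes it admissible in \eqref{def c}, and does not change the first two asymptotics. Hence $c\ge1$. Thus $c<1$ implies \eqref{f2}.
\end{remark}

\subsection{Modulation and the unstable mode}
Let
\[ \ka:=\|\dot\eta\|_{L^2(\cC)},\qquad A_\pm:=\LR{v\pm v_1/k\,|\,\cY}. \]
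Since $\dot\mu=-\mu\dot\ga\,\p_\ga L$, we have
\EQ{\label{dv}
 \mu\,\p_tv=v_1-\mu(\dot\ga\,\p_\ga W+\dot\rho\,\p_\rho W)(\mu y)+\dot\mu\,y\cdot\na v,\qquad|\dot\mu|\sim\ga\mu|\dot\ga|.}
Pair this with $Z$, and use \eqref{dW}, $\LR{Z|Z_0}\ne0$ and $\ga X\to0$. We obtain
\EQ{\label{dga}
 \mu|\dot\ga|\lec\ka+\mu,\qquad|\dot\mu|\lec\ga(\ka+\mu).}
The same computation shows that the condition $\LR{v|Z}=0$ is non-degenerate in $\ga$. So it determines $\ga(t)$ as a $C^1$ function by the implicit function theorem, as long as \eqref{boot} holds.

\begin{lemma}\label{test}
If $\na\fy\in L^2$ and $|\fy|\lec\LR y^{-9/8}(1+|v|)$, then
\EQ{\label{weak}
 \LR{\ddot\eta|\fy(\cdot/\mu)}=-\LR{\cL v|\fy}+O\big((\ga^{-5/2}+\ga X\|v\|_\om)\|\fy\|_{L^4(\om\,dy)}\big)+\ngl.}
Moreover,
\EQ{\label{hyp}
 \mu\dot A_\pm=\pm kA_\pm+O(\ga^{-5/2}+\ga X^2).}
\end{lemma}
\begin{proof}
We have $\ddot\eta=\De w-w-(1-\De)W+\Phi_\eta$. The contributions of $w$ and of the error in \eqref{eqW} are negligible, since $\|\fy(\cdot/\mu)\|_2\lec\mu$. So is that of $\Phi_\eta$ outside $\cC$, by \eqref{outer} and the decay of $\fy$. In $\cC$,
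\[ \big|\mu^2g(u)-\tfrac q4V-Vv\big|\lec\om\big(\ga^{-5/2}+\ga^{-3/2}|v|+\ga\cE v^2\big). \]
By \eqref{moments}, $\|v\|_\om\lec\ga^{-1}$ and $\|\cE v\|_{L^4(\om\,dy)}\lec X$. So H\"older's inequality gives \eqref{weak}.

Pairing \eqref{dv} with $\cY$, and using \eqref{dW}, \eqref{dga} and $\LR{Z_0|\cY}=0$, we get
\[ \mu\,\p_t\LR{v|\cY}=\LR{v_1|\cY}+O(\ga^{-5/2}+\ga X^2). \]
By \eqref{weak} with $\fy=\cY$, we have $\mu\,\p_t\LR{v_1|\cY}=k^2\LR{v|\cY}+O(\ga^{-5/2}+\ga X^2)$. These two relations give \eqref{hyp}.
\end{proof}

\section{Virial estimates}\label{s:vir}
The main term in \eqref{dG} is linear in $p-p_*$, so it is too large to be integrated directly. In this section we show that it is bounded from below by a time derivative, up to admissible terms. In addition to \eqref{boot}, we assume
\EQ{\label{boot2}
 |A_\pm|\le t^{-\nu-3\de/2}.}
Then $\LR{v|\cY}^2\le\e$. By \eqref{coer} and $P''\gec1$,
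\EQ{\label{coerG}
 X^2+(p-p_*)^2\lec\cG_0+C\e,\qquad\cQ\ge-C\e.}

\subsection{The Moser dilation}
Define $r_1$ by $G(r_1)=2$, and put
\[
 R(r):=\frac{rG^2}{\max(G,2)},\qquad\cM\eta:=\eta-2RG\,\p_r\Big(\frac\eta G\Big),\qquad b_1:=\LR{\dot\eta|\cM\eta}.
\]
Near the origin $\cM$ is essentially $-1-2r\log(\ell/r)\p_r$, the generator of the dilation mentioned in the introduction. It leaves $G$ unchanged. Since $R$ and $RG'/G$ are bounded and $|R\,\p_rW|\lec qG$, we have $|b_1|\lec pX$.

\begin{lemma}\label{vir1}
There is $c_2>0$ such that
\[
 \dot b_1\ge c_2\ga^2\ka^2-\cQ+p\big(2\pi\rho-P'(p)\big)-C\ga^{-1}\log\ga\,\|v\|_\om-C\e.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the linear terms.} Recall that $j=-rG'$, and let $j_1$ be the function equal to $j$ for $r<r_1$ and to $0$ for $r>r_1$. We integrate by parts. The boundary terms at $r=0$ vanish along a sequence, because $(\eta,\dot\eta)\in H^2\times H^1$.

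The kinetic term is
\[ \LR{\dot\eta|\cM\dot\eta}=\int\Big[1+\frac{2RG'}G+\frac{(rR)'}r\Big]\dot\eta^2dx. \]
The bracket equals $1+2G-3j\ge G$ for $r<r_1$, and $1+G^2-2Gj\ge0$ for $r>r_1$. Hence this term is at least $c_2\ga^2\ka^2$.

For the radial derivatives, let $\psi:=\eta/G$ and $\p_s:=rG^2\p_r$. Then
\[ (\p_r^2+r^{-1}\p_r-1)\eta=\frac{\p_r\p_s\psi}{rG},\qquad\cM\eta=G\Big(\psi-\frac{2\,\p_s\psi}{\max(G,2)}\Big), \]
and $\p_s(1/\max(G,2))=j_1$. Hence
\[ \LR{(\p_r^2+r^{-1}\p_r-1)\eta|\cM\eta}=-\int(1-j_1)G^2|\p_r\psi|^2dx. \]

The angular term is
\[ \LR{r^{-2}\p_\theta^2\eta|\cM\eta}=-\int\Big[1+\frac{2RG'}G+r\Big(\frac Rr\Big)'\Big]\frac{|\p_\theta\eta|^2}{r^2}dx. \]
This bracket equals $1-3j$ for $r<r_1$, and $1-2Gj\le1$ for $r>r_1$.

The function $(1-j_1)^{1/2}G\,\p_r(W/G)$ is negligible in $L^2$. Indeed, for $r\le\mu^{1/2}$ it is $O(G^{1/2})$, and for $r\ge\mu^{1/2}$ it is $O(\mu^2r^{-3})$. So we may replace $\eta$ by $w$ in the last two integrals. Using the identity $\|w\|_{H^1}^2=\int G^2|\na(w/G)|^2dx$, we obtain
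\EQ{\label{lin}
 \LR{(\De-1)\eta|\cM\eta}\ge-\|w\|_{H^1}^2+\int j_1\Big[G^2\Big|\p_r\frac wG\Big|^2+\frac{3|\p_\theta w|^2}{r^2}\Big]dx-\ngl.}

\emph{Step 2: the inner part controls the potential.} We show that the integral in \eqref{lin} is at least $\int Vv^2dy-C\e$. Let $r_2:=\mu^{1/2}$. On $r\le r_2$ we have $j_1=1-\ngl$. On $r\ge r_2$, the functions $\mu^{-2}V(\cdot/\mu)$ and $\mu^{-2}\cY(\cdot/\mu)$ are negligible in $L^2$.

For $w^\perp$, the claim follows from \eqref{hardy} and $V\le2|y|^{-2}$. For $\bar w$, let $\hat w$ be equal to $\bar w$ on $r\le r_2$, and be continued by a multiple of $G$ on $r\ge r_2$. Then \eqref{spec}, applied to $\hat w(\mu\,\cdot)$, gives
\[
 \int_{r<r_2}G^2\Big|\p_r\frac{\bar w}G\Big|^2dx=\|\hat w\|_{H^1}^2\ge\int V\bar v^2dy-k^2\LR{v|\cY}^2-\ngl.
\]
This proves the claim. Hence $\LR{(\De-1)\eta|\cM\eta}\ge-\cQ-C\e$.

\emph{Step 3: the nonlinear term.} Integrating by parts,
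\[
 \LR{\Phi_\eta|\cM\eta}=\int\Big(1+\frac{2RG'}G\Big)\eta\Phi_\eta+\frac{2(rR)'}r\Phi+2R\,\p_rU\,\Phi_U\,dx.
\]
The part outside $\cC$ is $O(\e)$ by \eqref{outer}. In $\cC$ we have $R=rG=\ngl$ and $j=1-\ngl$. So the above equals $\int_\cC T(w)\,dx+O(\e)$, where
\[ T(w):=(4G-2)f(B+w)-(W+w)g(B+w). \]
In $\cC$ we have $G=L-\log|y|+\ngl$ and $W=B-\rho+\ngl$. So \eqref{B2} gives
\EQ{\label{cancel}
 4G-2BW=2\ga\rho-4\s+4\zeta-4\log|y|+O\big(\ga^{-2}(1+\zeta)(\zeta+\log\ga)\big).}
By \eqref{f1}, $Wg(B)=f(B)(2BW-\be+O(\ga^{-3/2}))$. Hence \eqref{core1}, \eqref{means} and \eqref{def P} yield
\[
 \int_\cC T(0)\,dx=\frac\pi2p^2(2\ga\rho-4\s+\be+2)+O(\e)=p\big(2\pi\rho-P'(p)\big)+O(\e).
\]

It remains to estimate $T'(w)=(4G-3)g(B+w)-(W+w)g'(B+w)$. If $|w|\le\ga/4$, then $g'/g=2(B+w)+O(\ga^{-1})$ at $B+w$, so that
\[ T'(w)=g(B+w)\big[4G-2BW+O(1+\ga|w|)\big], \]
and we can use \eqref{cancel}. If $|w|>\ga/4$, we estimate the two terms of $T'$ separately by \eqref{core2}, and use $\ga^2\lec\ga|w|$. The same argument applies at $\vartheta w$ for $0\le\vartheta\le1$, and in both cases
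\[ \mu^2|T'(\vartheta w)|\lec\ga^{-1}\big(\log\ga+|\log|y||+\ga|v|\big)\LR y^{-3.7}\cE. \]
By Cauchy-Schwarz and \eqref{moments}, $\int_\cC|T(w)-T(0)|\,dx\lec\ga^{-1}\log\ga\,\|v\|_\om$. Adding the three steps, we obtain the lemma.
\end{proof}

\subsection{Equipartition in the core}
The terms linear in $\|v\|_\om$, in \eqref{dG} and in Lemma \ref{vir1}, are still too large. We now show that, on the time average, $\|v\|_\om$ is controlled by $\ka$.

We need an inverse of $\cL$ on radial functions. The second radial solution of $\cL Z_1=0$ is $Z_1:=1+Z_0\log|y|$, and $|y|(Z_0Z_1'-Z_0'Z_1)=1$. For a radial $h$, put $h^\circ:=h-Z\LR{h|Z_0}/\LR{Z|Z_0}$ and
\[
 \cK h(y):=\frac1{2\pi}\int_{|y'|>|y|}\big[Z_1(y)Z_0(y')-Z_0(y)Z_1(y')\big]h^\circ(y')\,dy'.
\]
Since $\LR{h^\circ|Z_0}=0$, the coefficient of $Z_1(y)$ is $O(|y|)$ near the origin. Hence $\na\cK h\in L^2_{loc}$, and $\cL\cK h=h^\circ$ in $\R^2$. By Cauchy-Schwarz,
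\EQ{\label{K}
 &\|\cK h\|_\I\lec\|\LR y^{7/4}h\|_2,\\
 &|\cK h|+|y||\na\cK h|\lec\LR y^{-9/8}\|\LR y^{9/4}h\|_2.}
We define a linear operator $\cS$ and two functionals by
\begin{gather*}
 \cS v:=\cK(\om\bar v)+\LR y^{-3/2}v^\perp,\qquad b_2:=\LR{\dot\eta|(\cS v)(\cdot/\mu)},\\
 \cD^2:=\|\bar v\|_\om^2+\|\na(\LR y^{-3/4}v^\perp)\|_2^2.
\end{gather*}
By \eqref{hardy}, $\|v\|_\om\le\cD$. By \eqref{K} and \eqref{moments},
\EQ{\label{S}
 \|\LR y^{1/16}\cS h\|_2\lec\|\LR y^{-5/4}h\|_2,\qquad\|\LR y^{1/16}y\cdot\na\cS v\|_2\lec X,}
where $h$ is any even function. In particular $b_2$ is negligible.

\begin{lemma}\label{vir2}
$\dot b_2\le-\frac14\cD^2+C\ka^2+C\ga^{-5}$.
\end{lemma}
\begin{proof}
Let $\fy:=\cS v$. Then
\[ \dot b_2=\LR{\ddot\eta|\fy(\cdot/\mu)}+\LR{v_1|\cS(\mu\,\p_tv)-\dot\mu\,y\cdot\na\fy}. \]
We have $\|\LR y^{-1/16}v_1\|_2\le\ka+\ngl$. By \eqref{dv}, \eqref{dga} and $\ga X\le1$,
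\[ \|\LR y^{-5/4}\mu\,\p_tv\|_2+|\dot\mu|X\lec\ka+\ngl. \]
So \eqref{S} shows that the last pairing is $O(\ka^2)+\ngl$.

For the first pairing we use \eqref{weak}. Since $\LR{v|Z}=0$, we have $\LR{\cL\bar v|\cK(\om\bar v)}=\|\bar v\|_\om^2$. With $h:=\LR y^{-3/4}v^\perp$, we get from \eqref{hardy}
\[
 \LR{\cL v^\perp|\LR y^{-3/2}v^\perp}\ge\|\na h\|_2^2-\Big(2+\frac9{16}\Big)\int\frac{h^2}{|y|^2}dy\ge\frac13\|\na h\|_2^2.
\]
Thus $\LR{\cL v|\fy}\ge\cD^2/3$. By \eqref{K}, and by \eqref{wTM} applied to $h$, we have $\|\fy\|_{L^4(\om\,dy)}\lec\cD$. So the error in \eqref{weak} is $O(\ga^{-5/2}\cD+\ga X\cD^2)+\ngl$. Since $\ga X\to0$, the lemma follows.
\end{proof}

\subsection{The monotonicity formula}
We put
\[
 b:=b_1-\frac{b_2}{p_*},\qquad N(t):=\frac\nu t\,\frac{P'(p_*)}{p_*P''(p_*)},\qquad\mathcal F:=\cG+Nb.
\]
By the properties of $P$ and \eqref{U}, we have $N=(\nu+o(1))/t$ and $|\dot N|\lec t^{-2}$. Hence $|Nb|+t|\dot Nb|\lec\e$, and $\mathcal F=\cG_0+O(\e)$.

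\begin{proposition}\label{mono}
Under \eqref{boot} and \eqref{boot2}, we have for large $t$
\[ \frac d{dt}\big(t^{2\nu+\de}\mathcal F\big)\ge-Ct^{-1-3\de/2}. \]
\end{proposition}
\begin{proof}
We combine Lemmas \ref{vir1} and \ref{vir2}. Since $p_*^{-1}\sim\ga\ll\ga^2$, the term $C\ka^2/p_*$ is absorbed by $c_2\ga^2\ka^2$. By Young's inequality and \eqref{eps},
\[ \ga^{-1}\log\ga\,\cD\le\vartheta\ga\cD^2+C_\vartheta\e\qquad\text{for every }\vartheta>0. \]
Hence, for some $c_3>0$,
\[ \dot b\ge c_3\ga\cD^2-\cQ-p\big(P'(p)-P'(p_*)\big)-C\e. \]
Either $P'''=0$, or $pP'''$ is bounded and $P''\to\I$. So the Taylor expansion gives
\[ p\big(P'(p)-P'(p_*)\big)=p_*P''(p_*)(p-p_*)+(2+o(1))\Pi. \]
Using \eqref{coerG}, we deduce that
\[ \dot b\ge c_3\ga\cD^2-p_*P''(p_*)(p-p_*)-(2+o(1))\cG_0-C\e. \]
We multiply this by $N$ and add \eqref{dG}. The terms linear in $p-p_*$ cancel by \eqref{def p*}. The term $\rho\|v\|_\om\lec\ga^{-1}\log\ga\,\cD$ is absorbed as above. Since $\cG_0\ge-C\e$, we obtain
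\[ \dot{\mathcal F}\ge-\frac{2\nu+\de}t\mathcal F-\frac Ct\e, \]
which is the assertion.
\end{proof}

\section{Construction of the concentrating solution}\label{s:con}
\subsection{Uniform estimates backward in time}
Fix a large $t_0$, and let $T>t_0$. For $s\in[-1,1]$, let $u^s$ be the solution with the data at $t=T$ given by
\[ p=p_*,\qquad v=\tfrac s2T^{-\nu-3\de/2}\cY,\qquad v_1=-kv. \]
These data are even and belong to $H^2\times H^1$. They satisfy \eqref{boot} with the strict inequality, and
\[ A_+(T)=0,\qquad A_-(T)=sT^{-\nu-3\de/2},\qquad\mathcal F(T)\lec\e(T). \]

\begin{lemma}\label{shoot}
If $t_0$ is large enough, then for every $T>t_0$ there is $s\in[-1,1]$ such that $u^s$ exists and satisfies \eqref{boot} and \eqref{boot2} on $[t_0,T]$.
\end{lemma}
\begin{proof}
Let $[t_s,T]\subset[t_0,T]$ be the largest interval on which $u^s$ satisfies \eqref{boot} and \eqref{boot2}. The solution cannot blow up under these conditions. Indeed, on a compact time interval $(U+W,\dot U)$ stays bounded in $H^2\times H^1$, and $X$ is small.

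On $[t_s,T]$, Proposition \ref{mono} gives
\[ t^{2\nu+\de}\mathcal F(t)\le T^{2\nu+\de}\mathcal F(T)+Ct^{-3\de/2}\lec t^{-3\de/2}, \]
that is, $\mathcal F\le C\e$. By \eqref{coerG},
\[ X+|p-p_*|\lec t^{-\nu-5\de/4}. \]
So the inequality in \eqref{boot} is never saturated, if $t_0$ is large.

Let $\hat A_\pm:=t^{\nu+3\de/2}A_\pm$. By \eqref{hyp}, $\mu\,\p_t\hat A_\pm=\pm k\hat A_\pm+o(1)$ on $[t_s,T]$. Hence, going backward in time, $|\hat A_+|$ cannot reach $1$, while $|\hat A_-|$ crosses $1$ transversally if it reaches it.

Suppose that $t_s>t_0$ for all $s$. Then $\hat A_-(t_s)\in\{1,-1\}$. By the transversality and the continuous dependence on the data, the map $s\mapsto\hat A_-(t_s)$ is continuous on $[-1,1]$. It is the identity at $s=\pm1$, where $t_s=T$. This is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{bubble}}
Let $u_n$ be the solution given by Lemma \ref{shoot} for $T=T_n\to\I$, with the parameter $\ga_n(t)$. On each compact time interval, \eqref{boot} confines $\ga_n$ to a compact set. So $(u_n,\dot u_n)$ is bounded there in $H^1\times L^2$, and $g(u_n)$ is bounded in $L^2$.

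By the Arzel\`a-Ascoli and Rellich theorems, a subsequence of $(u_n,\dot u_n)$ converges weakly for every $t\ge t_0$, and $u_n$ converges almost everywhere, to some $u$. Then $g(u_n)$ converges weakly to $g(u)\in L^\I_{loc}([t_0,\I);L^2)$. Hence $u$ solves \eqref{NLKG}, and it is continuous in the energy space by the Duhamel formula.

For each $t$, let $\ga(t)$ be a limit point of $\ga_n(t)$. Then \eqref{boot} passes to the limit, which is the desired estimate. Finally,
\[ E(u)=E(U)+\cH+\LR{\dot U|\dot\eta}+\LR{(1-\De)U-g(U)|\eta}. \]
As $t\to\I$, the last two terms vanish, because $\|\eta\|_2+\|\dot\eta\|_2\to0$. The first assertion of Lemma \ref{energy} uses only \eqref{boot}, and it gives $\cH\to m$. Hence $E(u)=m+E(U)$.\qed

\subsection{Proof of Theorem \ref{main}}
We apply Theorem \ref{bubble} to the background of Proposition \ref{back} with $E_0=E-m$, and translate the time by $t_0$. We have $q/p\to1$, and $U-\phi\to0$ in the energy space. This gives the asymptotic formula for $u$, and with it the boundedness. The rate of $\ga$ follows from $p/p_*\to1$, \eqref{def P}, \eqref{def p*} and $\rho=\rho_0t^{-\nu}(1+o(1))$.

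Suppose that $u$ scatters to a free solution $\tilde\phi$. Then the free solution $\tilde\phi-\phi$ tends to $0$ in $L^2\times H^{-1}$. Since that norm is conserved, $\tilde\phi=\phi$. This contradicts $\|\na(u-\phi)\|_2^2\to4\pi$, which follows from \eqref{normW}.\qed

\end{document}
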